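\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial bounds for 4D energy-critical NLS]
{Polynomial Strichartz bounds and exponential scale coupling for the defocusing energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that solutions of the defocusing cubic Schr\"odinger equation in $\R\times\R^4$ obey all Strichartz estimates of regularity $0\le s\le\frac14$, endpoint included, with constants polynomial in the energy. The data lie in $H^1$ and need no symmetry. We also show that two components of a solution of energy $E$ can interact strongly when the ratio of their frequencies is as large as $\exp(E^{c})$. Thus the exponential frequency separation used in the induction on energy of Ryckman and Visan is needed for decoupling. Their question of a polynomial bound at $s=1$ is not settled here.
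\end{abstract}

\maketitle

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=|u|^2u\\
u(0,x)=u_0(x)
\end{cases}
\end{equation}
for a function $u:\R\times\R^4\to\C$. Its flow conserves the mass and the energy,
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\tfrac12|\nabla u|^2+\tfrac14|u|^4\,dx .
\]
The symmetry $u\mapsto\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x)$ fixes the energy and multiplies the mass by $\lambda^2$.

Large radial solutions of energy-critical equations were first controlled by Bourgain \cite{B}. Tao \cite{T} later gave a spacetime bound exponential in a power of the energy, also in the radial case. Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} removed the symmetry in three dimensions. For \eqref{nls}, Ryckman and Visan \cite{RV} proved that every finite-energy solution is global and scatters, and that
\begin{equation}\label{rv}
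\|u\|_{L^6_{t,x}(\R\times\R^4)}\le C\uparrow\uparrow\uparrow\uparrow CE^C .
\end{equation}
They deduce the other Strichartz bounds, including those at the level of $L^2$, from \eqref{rv}. These bounds therefore inherit its growth.

In their last section, Ryckman and Visan suggest that the true bound may be polynomial, and that induction on energy could not prove this. We address both points. Our first result gives polynomial bounds at low regularity. The norms $\dot S^s$ are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:poly}
Let $u$ be the solution of \eqref{nls} with data $u_0\in H^1(\R^4)$, of mass $M$ and energy $E$. Then, with absolute implicit constants,
\begin{align}
\|u\|_{\dot S^0}&\lesssim(1+E)^{1/3}\,M^{1/2},\label{s0}\\
\|u\|_{\dot S^s}&\lesssim(1+E)^{3/8}\,E^{s/2}M^{(1-s)/2}\qquad(0\le s\le\tfrac14),\label{ss}\\
\|P_{\le N}u\|_{L^6_{t,x}}^6&\lesssim E^{7/8}\,(N^2M)^{3/4}\qquad(N>0).\label{l6}
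\end{align}
\end{theorem}

These estimates are invariant under scaling. The polynomial bound asked for in \cite{RV} corresponds to \eqref{ss} at $s=1$, with any power of $1+E$. We fall short of that case, so Theorem~\ref{thm:poly} is a partial answer only.

Induction on energy rests on a superposition principle: if the data split into two pieces with widely separated frequencies, then the solution is close to the sum of the two separate solutions. The argument in \cite[Section 4]{RV} needs a separation exponential in the available spacetime bound. Our second result shows that an exponential is needed for the principle itself, however good that bound may be. We write $u_f$ for the solution with data $f$.

\begin{theorem}\label{thm:coupling}
There is a Schwartz function $\chi$, with $\hat\chi$ supported in the unit ball, for which the following holds. For every sufficiently large $E$ there is a Schwartz function $f$, with $E(f)\sim E$ and $\hat f$ supported in $\{|\xi|\ge1\}$, such that
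\begin{equation}\label{coupling}
\sup_{t\ge0}\|u_{f+g}(t)-u_f(t)-u_g(t)\|_{\dot H^1}\ge E^{2/5}
\end{equation}
whenever $g(x)=K^{-1}\chi(x/K)$ and $E\le K\le\exp(E^{1/1000})$.
\end{theorem}

The function $g$ has energy $E(\chi)\sim1$, and its frequencies are at most $1/K$. We have not optimized the exponents.

\subsection{Outline of the proofs}
Theorem~\ref{thm:poly} follows from Strichartz estimates and the Morawetz-type inequality
\begin{equation}\label{mor}
\int_\R\int_{\R^4}|u|^{9/2}\,dx\,dt\le\frac2{\sqrt\pi}\,M^{3/4}E^{1/2}.
\end{equation}
A heuristic count shows why this is the right tool. Suppose $u$ concentrates $n$ times at frequency $N$. The interaction Morawetz inequality used in \cite{CKSTT,RV} gives $n\lesssim_E(N^2M)^{3/2}$. The endpoint norm $L^2_tL^4_x$ requires $n\lesssim_E N^2M$. Inequality \eqref{mor} gives $n\lesssim_E(N^2M)^{3/4}$.

The multiplier for \eqref{mor} is the optimal transport map from the mass density to a Gaussian. This idea is not ours. Serre \cite{S} used Brenier's map to bound $\iint\rho^{1/d}p$ for a gas of density $\rho$ and pressure $p$ in $\R^d$. Inequality \eqref{mor} is the Schr\"odinger counterpart of his estimate, and we claim no priority for it. The sign of the dispersive term comes from a computation of Kolesnikov \cite{K}. We give the full proof in Section~\ref{sec:mor} and deduce Theorem~\ref{thm:poly} in Section~\ref{sec:poly}.

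For Theorem~\ref{thm:coupling} we take $f$ to be a sum of two wide wave packets with orthogonal frequencies. They occupy opposite corners of a resonant square. The low-frequency wave $g$ supplies a seed of size $1/K$ at a third corner, and this seed grows exponentially in time. The instability of a resonant rectangle is the one used on the torus in \cite{CKSTT2}. Our ansatz and the use of the Wiener algebra follow Carles, Dumas, and Sparber \cite{CDS}; see also \cite{CCT} for related instabilities. The difficulty is that the seed is exponentially small, so the error made by localizing in space must be smaller still. We achieve this in Section~\ref{sec:coupling} by working in an analytic norm.

\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$ with an absolute constant $C$. In contrast to \cite{RV}, implicit constants never depend on the energy. We normalize the Fourier transform so that $f(x)=\int e^{ix\cdot\xi}\hat f(\xi)\,d\xi$. The operator $P_{\le N}$ is a smooth projection to frequencies $|\xi|\lesssim N$. In Sections~\ref{sec:prelim} and~\ref{sec:mor}, subscripts $j,k,p,q,r,s$ on scalar functions denote spatial derivatives, and repeated indices are summed. For matrices we write $A:B=\tr(AB)$.

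\section{Strichartz estimates and transport maps}\label{sec:prelim}

\subsection{Strichartz estimates}
Call $(q,r)$ admissible if $2\le q\le\infty$ and $\frac2q+\frac4r=2$. Define
\[
\|u\|_{\dot S^s}:=\sup_{(q,r)\ \mathrm{admissible}}\bigl\||\nabla|^su\bigr\|_{L^q_tL^r_x(\R\times\R^4)}.
\]
If $iu_t+\Delta u=F$, then by \cite{KT}
\begin{equation}\label{str}
\|u\|_{\dot S^s}\lesssim\|u(0)\|_{\dot H^s}+\bigl\||\nabla|^sF\bigr\|_{L^{q'}_tL^{r'}_x}
\end{equation}
for every admissible $(q,r)$. We will use the pairs $(3,3)$ and $(2,4)$.

From \cite{RV} we take only qualitative facts. Solutions of \eqref{nls} are global, Schwartz data give solutions that are smooth in time with values in the Schwartz class, and solutions depend continuously on their data in $\dot H^1$.

\subsection{Transport maps}
Let $\gamma(y)=(2\pi)^{-2}e^{-|y|^2/2}$. Let $\rho=e^{-V}$ be a smooth density on $\R^4$ with finite second moment, total mass $m$, and bounded $D^2V$. Put
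\[
W(\rho):=\sup_\pi\int x\cdot y\,d\pi(x,y),
\]
where $\pi$ ranges over the measures with marginals $\rho\,dx$ and $m\gamma\,dy$. We use three known results.
\begin{itemize}
\item There is a convex function $a$ such that $\nabla a$ pushes $\rho$ forward to $m\gamma$, and $W(\rho)=\int x\cdot\nabla a\,\rho\,dx$ (Brenier \cite{Br}).
\item The map $\nabla a$ is a smooth diffeomorphism of $\R^4$ (Caffarelli's regularity theory; see \cite{CF} for unbounded domains).
\item If $D^2V\le\Lambda I$, then $D^2a\le\sqrt\Lambda\,I$ (Caffarelli's contraction theorem \cite{Ca}; see \cite{CP} for this form).
\end{itemize}
In particular,
\begin{equation}\label{ma}
\rho=m\,\gamma(\nabla a)\det D^2a,\qquad\int\rho|\nabla a|^2\,dx=4m .
\end{equation}
Since $\gamma\le(2\pi)^{-2}$, the arithmetic-geometric mean inequality gives
\begin{equation}\label{amgm}
\Delta a\ge4(\det D^2a)^{1/4}\ge4\sqrt{2\pi}\,(\rho/m)^{1/4}.
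\end{equation}

\begin{lemma}[cf.\ \cite{K}]\label{lem:sign}
With the notation above, $\int\rho\;D^2a:D^2V\,dx\ge0$.
\end{lemma}

\begin{proof}
Let $H=D^2a$, and let $(a^{pq})$ be its inverse. The cofactor matrix of $H$ is divergence-free, so \eqref{ma} gives $\partial_p(\rho a^{pq})=-\rho a_q$. Hence the operator $L\phi:=a^{pq}\phi_{pq}-a_p\phi_p$ satisfies $\rho L\phi=\partial_p(\rho a^{pq}\phi_q)$.

By \eqref{ma}, $V=\frac12|\nabla a|^2-\log\det H+\mathrm{const}$. Differentiating twice, we find
\[
V_{jk}=-La_{jk}+(H^2)_{jk}+\tr\bigl(H^{-1}(\partial_jH)H^{-1}(\partial_kH)\bigr).
\]
The last term is the Gram matrix of the symmetric matrices $H^{-1/2}(\partial_jH)H^{-1/2}$. Thus the last two terms are positive semidefinite, and $a_{jk}V_{jk}\ge-a_{jk}La_{jk}$.

Let $\theta\in C_c^\infty(\R^4)$ equal one near the origin, and set $\zeta=\theta(\nabla a/R)$. This function has compact support because $\nabla a$ is a homeomorphism. Integrating by parts and completing the square,
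\begin{align*}
\int\zeta^2\rho\,a_{jk}V_{jk}\,dx
&\ge\int\rho\,a^{pq}\,\partial_p(\zeta^2a_{jk})\,a_{jkq}\,dx\\
&\ge-\int\rho\,a_{jk}a_{jk}\,a^{pq}\zeta_p\zeta_q\,dx .
\end{align*}
Now $a^{pq}\zeta_p\zeta_q=R^{-2}a_{rs}(\theta_r\theta_s)(\nabla a/R)$, and $H$ is bounded. So the right-hand side tends to zero as $R\to\infty$. The lemma follows by dominated convergence.
\end{proof}

\section{The Morawetz inequality}\label{sec:mor}

\begin{proposition}\label{prop:mor}
Every Schwartz solution of \eqref{nls} satisfies \eqref{mor}.
\end{proposition}

\subsection{The setup}
Fix a compact time interval $I$ and $0<\eps\le1$. To avoid the zeros of $u$, we add a fixed background $\beta(x)=(1+|x|^2)^{-5}$ and define
\[
\rho:=|u|^2+\eps\beta=e^{-V},\qquad J:=2\im(\bar u\nabla u),\qquad v:=J/\rho .
\]
The mass $m=M+\eps\int\beta$ of $\rho$ is constant in time. As $|u|^2/\beta$ is Schwartz, $D^2V$ is bounded and $v$ is Schwartz, uniformly on $I$. The local conservation laws for mass and momentum are
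\[
\rho_t+\dv J=0,\qquad
J_t+\dv\bigl(4\re(\nabla\bar u\otimes\nabla u)-D^2|u|^2+|u|^4I\bigr)=0 .
\]
Together they give
\begin{equation}\label{newton}
\rho\,(v_t+v\cdot\nabla v)=-\dv\Pi,
\end{equation}
where $\Pi$ is the Schwartz tensor
\[
\Pi:=4\re(\nabla\bar u\otimes\nabla u)-\rho^{-1}J\otimes J-D^2|u|^2+|u|^4I .
\]

\begin{lemma}\label{lem:stress}
As symmetric matrices, $\Pi\ge\rho\,D^2V+(|u|^4-C\eps\beta)I$ for an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector, and let $U=(u,\sqrt{\eps\beta})\in\C^2$. Then $|U|^2=\rho$ and $2\bar U\cdot\partial_eU=\partial_e\rho+iJ\cdot e$. By Cauchy--Schwarz,
\[
\frac{(\partial_e\rho)^2+(J\cdot e)^2}{\rho}\le4|\partial_eU|^2=4|\partial_eu|^2+\eps\frac{(\partial_e\beta)^2}{\beta}.
\]
Since $\partial_e^2|u|^2=\partial_e^2\rho-\eps\partial_e^2\beta$, it follows that
\[
e\cdot\Pi e\ge|u|^4-\rho\,\partial_e^2\log\rho+\eps\beta\,\partial_e^2\log\beta .
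\]
Finally, $D^2\log\beta$ is bounded.
\end{proof}

\subsection{Convexity of the transport functional}
Write $W(t):=W(\rho(t))$. Fix $t$ in the interior of $I$, and let $a$ be the potential associated with $\rho(t)$. Let $X_h$ be the flow of $v$ from time $t$ to time $t+h$. It pushes $\rho(t)$ forward to $\rho(t+h)$. The pair $(X_h,\nabla a)$ therefore defines a competitor for $W(t+h)$, and
\begin{equation}\label{competitor}
W(t+h)-W(t)\ge\int\bigl(X_h(x)-x\bigr)\cdot\nabla a(x)\,\rho(t,x)\,dx .
\end{equation}

We draw two consequences from \eqref{competitor}. First, $\int\rho|v|^2\le4\|\nabla u\|_2^2\le8E$ at all times. Hence $\|X_h-x\|_{L^2(\rho(t))}\le\sqrt{8E}\,|h|$. Using \eqref{ma}, and then exchanging the two times, we get
\begin{equation}\label{lip}
|W(t+h)-W(t)|\le\sqrt{32\,mE}\;|h| .
\end{equation}

Second, $X_h+X_{-h}-2x=h^2(v_t+v\cdot\nabla v)+O(|h|^3)$ uniformly in $x$. Add \eqref{competitor} for $h$ and $-h$, use \eqref{newton}, and integrate by parts. This gives
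\[
\liminf_{h\to0}\frac{W(t+h)+W(t-h)-2W(t)}{h^2}\ge\int D^2a:\Pi\,dx .
\]
Because $D^2a\ge0$, Lemmas~\ref{lem:stress} and~\ref{lem:sign} bound the right-hand side from below by $\int(|u|^4-C\eps\beta)\Delta a\,dx$. The background term is small. Indeed, $|\nabla\beta|\lesssim\beta$ and $\eps\beta\le\rho$, so
\[
\eps\int\beta\,\Delta a\,dx\lesssim\eps\int\beta|\nabla a|\,dx
\le\Bigl(\eps\int\beta\Bigr)^{1/2}\Bigl(\int\rho|\nabla a|^2\Bigr)^{1/2}\lesssim\sqrt{\eps m}.
\]
By \eqref{amgm}, the lower second symmetric derivative of $W$ at $t$ is thus at least
\[
G(t):=4\sqrt{2\pi}\,m^{-1/4}\int|u(t,x)|^{9/2}\,dx-C\sqrt{\eps m}.
\]

\begin{proof}[Proof of Proposition~\ref{prop:mor}]
The function $G$ is continuous. Subtract a second primitive of $G$ from $W$. The result is continuous and has nonnegative lower second symmetric derivative at every interior point, so it is convex. Hence $W'(t_2)-W'(t_1)\ge\int_{t_1}^{t_2}G\,dt$ for almost all $t_1<t_2$ in $I$. By \eqref{lip},
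\[
4\sqrt{2\pi}\,m^{-1/4}\int_I\int|u|^{9/2}\,dx\,dt\le2\sqrt{32\,mE}+C|I|\sqrt{\eps m}.
\]
Now let $\eps\to0$, and then let $I$ increase to $\R$.
\end{proof}

\section{Polynomial spacetime bounds}\label{sec:poly}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Approximate $u_0$ in $H^1$ by Schwartz functions. The corresponding solutions converge to $u$ in $\dot H^1$, locally uniformly in time. By lower semicontinuity of the norms involved, we may therefore assume that $u$ is Schwartz.

Proposition~\ref{prop:mor} gives
\[
\bigl\||u|^2u\bigr\|_{L^{3/2}_{t,x}}=\|u\|_{L^{9/2}_{t,x}}^3\lesssim M^{1/2}E^{1/3}.
\]
With \eqref{str}, this proves \eqref{s0}.

Next we take $s=\frac14$. At a fixed time, the fractional chain rule \cite{CW} gives
\[
\bigl\||\nabla|^{1/4}(|u|^2u)\bigr\|_{4/3}\lesssim\bigl\||\nabla|^{1/4}u\bigr\|_{24/7}\,\|u\|_{48/11}^2 .
\]
By the Gagliardo--Nirenberg and H\"older inequalities,
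\[
\bigl\||\nabla|^{1/4}u\bigr\|_{24/7}\lesssim\|\nabla u\|_2^{1/4}\|u\|_{9/2}^{3/4},\qquad
\|u\|_{48/11}\le\|u\|_4^{1/4}\|u\|_{9/2}^{3/4}.
\]
Since $\|\nabla u\|_2\lesssim E^{1/2}$ and $\|u\|_4\lesssim E^{1/4}$, we obtain
\[
\bigl\||\nabla|^{1/4}(|u|^2u)\bigr\|_{L^2_tL^{4/3}_x}\lesssim E^{1/4}\|u\|_{L^{9/2}_{t,x}}^{9/4}\lesssim E^{1/2}M^{3/8}.
\]
Also $\|u_0\|_{\dot H^{1/4}}\lesssim E^{1/8}M^{3/8}$. So \eqref{str} yields \eqref{ss} for $s=\frac14$. The other values of $s$ follow by interpolation with \eqref{s0}.

Finally, Bernstein's inequality gives $\|P_{\le N}u\|_{L^\infty_{t,x}}\lesssim NE^{1/4}$. Hence
\[
\|P_{\le N}u\|_{L^6_{t,x}}^6\lesssim(NE^{1/4})^{3/2}\|u\|_{L^{9/2}_{t,x}}^{9/2}\lesssim E^{7/8}(N^2M)^{3/4},
\]
which is \eqref{l6}.
\end{proof}

\section{Coupling of widely separated frequencies}\label{sec:coupling}

In this section we prove Theorem~\ref{thm:coupling}. Subscripts now label Fourier modes.

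\subsection{The setup}
Let $\hat\chi$ be smooth, even, nonnegative, supported in the unit ball, and of integral one. Then $\chi$ is real and $\chi(0)=1$. Set
\[
A=E^{1/1000},\qquad \sigma=A^{-1},\qquad B=A^{11},\qquad k=A^{40},\qquad R=A^{230},
\]
and define
\[
f(x)=\chi(x/R)\bigl(e^{ikx_1}+e^{ikx_2}\bigr).
\]
Then $E(f)\sim k^2R^4=E$, and $\hat f$ has the required support. Given $A^{1000}\le K\le e^A$, define $T$ by
\[
K^{-1}e^{\sqrt3T}=A^{-40}.
\]
Thus $\log A\le T\le A$. All estimates below are on $[0,T]$, with $A$ large.

We identify $n\in\Z^2$ with $(n_1,n_2,0,0)$ and look for approximate solutions of the form
\begin{equation}\label{ansatz}
U(t,x)=\sum_{n\in\Z^2}b_n(t,x/R)\,e^{i(kn\cdot x-k^2|n|^2t)}.
\end{equation}
We measure the profiles $b_n(y)$ in the Banach space $X$ with norm
\[
\|b\|:=\sum_n\int e^{\sigma(|n|+|\eta|)}\,|\hat b_n(\eta)|\,d\eta .
\]
Let $X_1$ be the subspace of sequences supported on the line $n_1+n_2=1$.

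For $n=n'-n''+n'''$, put
\[
\Omega:=|n|^2-|n'|^2+|n''|^2-|n'''|^2=2(n'-n'')\cdot(n'''-n'').
\]
Summing over such triples, we define
\begin{gather*}
\mathcal R(b)_n=-i\sum_{\Omega=0}b_{n'}\bar b_{n''}b_{n'''},\qquad
\mathcal N(t,b)_n=-i\sum_{\Omega\ne0}e^{ik^2\Omega t}\,b_{n'}\bar b_{n''}b_{n'''},\\
\mathcal B(t,b)_n=\sum_{\Omega\ne0}\frac{e^{ik^2\Omega t}}{k^2\Omega}\,b_{n'}\bar b_{n''}b_{n'''}.
\end{gather*}
The weight in the norm is submultiplicative. So $\mathcal R$, $\mathcal N$, and $k^2\mathcal B$ come from real trilinear maps on $X$ of norm at most one. All three preserve $X_1$.

The function \eqref{ansatz} solves \eqref{nls} provided that
\[
\dot b_n=-i\omega_n(D)b_n+\mathcal R(b)_n+\mathcal N(t,b)_n,\qquad
\omega_n(\eta)=\frac{2k\,n\cdot\eta}{R}+\frac{|\eta|^2}{R^2}.
\]
We truncate only the linear term. Let $\mathcal D$ be the multiplier with symbol $-i\omega_n(\eta)$ where $|n|+|\eta|\le B$, and zero elsewhere. Its norm on $X$ is at most $3kB^2/R\le A^{-100}$. We study the ordinary differential equation
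\begin{equation}\label{ode}
\dot b=\mathcal Db+\mathcal R(b)+\mathcal N(t,b)
\end{equation}
in $X$. The next lemma shows that the truncation costs an exponentially small error. We write $\|h\|_{\mathcal W}=\int|\hat h|\,d\xi$ for the norm of the Wiener algebra.

\begin{lemma}\label{lem:approx}
Let $b$ solve \eqref{ode} with $\|b\|\le A^4$ on $[0,T]$. Define $U$ by \eqref{ansatz}, and suppose $U(0)$ is Schwartz. Then the solution $u$ of \eqref{nls} with data $U(0)$ satisfies $\|u-U\|_{\mathcal W}\le e^{-A^9}$ on $[0,T]$.
\end{lemma}

\begin{proof}
We have $\|U\|_{\mathcal W}\le\|b\|\le A^4$. The error $iU_t+\Delta U-|U|^2U$ comes only from the region $|n|+|\eta|>B$. Its $\mathcal W$-norm is therefore at most
\[
\sup_{\lambda>B}3k\lambda^2e^{-\sigma\lambda}\,\|b\|\le e^{-A^{10}/2}.
\]
The free propagator is an isometry of the algebra $\mathcal W$. As long as $\|u-U\|_{\mathcal W}\le1$, Duhamel's formula and Gronwall's inequality give
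\[
\|u-U\|_{\mathcal W}\le A\,e^{-A^{10}/2}\exp\bigl(3(A^4+1)^2A\bigr)\le e^{-A^9}.
\]
A continuity argument completes the proof.
\end{proof}

\subsection{The linearized resonant system}
The resonant system $\dot z=\mathcal R(z)$ has the explicit solution $\alpha(t)\in X_1$ given by
\[
\alpha_{e_1}=\alpha_{e_2}=\chi\,e^{-3it\chi^2},\qquad\alpha_n=0\ \text{ for all other }n .
\]
Let $S(t,s)$ be the real-linear propagator of the linearized equation $\dot d=D\mathcal R(\alpha(t))\,d$.

\begin{lemma}\label{lem:lin}
For $0\le s\le t\le A$ we have $\|\alpha(t)\|\lesssim A^3$ and
\begin{equation}\label{prop}
\|S(t,s)\|_{X\to X}\lesssim A^9e^{\sqrt3(t-s)},\qquad\|S(t,s)\|_{X_1\to X_1}\lesssim A^9 .
\end{equation}
If $h\in X$ is supported on the mode $n=0$, then
\begin{equation}\label{growth}
\bigl|(S(t,0)h)_{e_1+e_2}(y)\bigr|=\tfrac2{\sqrt3}\sinh\bigl(\sqrt3\,t\chi(y)^2\bigr)\,|h_0(y)| .
\end{equation}
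\end{lemma}

\begin{proof}
We first bound two multiplication operators on $X$. Multiplication by $\chi$ has norm at most $e^\sigma$. So multiplication by $e^{\pm\tau\chi^2}$ has norm $O(e^\tau)$ for $0\le\tau\le3A$.

Next let $\phi=e^{i\tau\chi^2}-1$, with $|\tau|\le3A$. For $z=\pm2\sigma e_j$ we have $|\im\chi^2(y+iz)|\lesssim\sigma$. Hence $\|\phi(\cdot+iz)\|_{H^3}\lesssim A^3$. Since $e^{\sigma|\eta|}\le\sum_ze^{-z\cdot\eta}$, Cauchy--Schwarz gives $\int e^{\sigma|\eta|}|\hat\phi|\,d\eta\lesssim A^3$. Thus multiplication by $e^{i\tau\chi^2}$ has norm $O(A^3)$. This also proves the bound on $\alpha$.

Now write $d=e^{-3it\chi^2}w$. We list the resonant triples with two entries in $\{e_1,e_2\}$. The linearized equation then splits into blocks of four kinds.

(i) For $\{n,\tilde n\}=\{e_1,e_2\}$,
\[
i\dot w_n=2\chi^2\re(w_n+2w_{\tilde n}).
\]
The real parts are constant, so this block has a propagator of norm $O(A)$.

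(ii) For $\{n,\tilde n\}=\{(l+1,l),(l,l+1)\}$ with $l\ne0$,
\[
i\dot w_n=\chi^2(w_n+2w_{\tilde n}).
\]
The sum and the difference of the two modes are multiplied by $e^{-3i(t-s)\chi^2}$ and $e^{i(t-s)\chi^2}$, respectively. Note that $|n|=|\tilde n|$.

(iii) For the remaining two corners of the square,
\[
\frac d{dt}\begin{pmatrix}w_0\\ \bar w_{e_1+e_2}\end{pmatrix}
=\chi^2\,\mathbb M\begin{pmatrix}w_0\\ \bar w_{e_1+e_2}\end{pmatrix},\qquad
\mathbb M=\begin{pmatrix}-i&-2i\\2i&i\end{pmatrix}.
\]
Since $\mathbb M^2=3I$, the propagator over a time $\tau$ is
\[
\cosh(\sqrt3\,\tau\chi^2)\,I+\tfrac1{\sqrt3}\sinh(\sqrt3\,\tau\chi^2)\,\mathbb M .
\]
It has norm $O(e^{\sqrt3\tau})$, and it gives \eqref{growth}.

(iv) Every other mode satisfies $i\dot w_n=\chi^2w_n$.

Only blocks (i) and (iv) occur in $X_1$. Passing from $d$ to $w$ and back costs a factor $O(A^6)$. This proves \eqref{prop}.
\end{proof}

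\subsection{Growth of the seed}
We remove the nonresonant terms by setting $z=b+\mathcal B(t,b)$. Since $\partial_t\mathcal B=-\mathcal N$, equation \eqref{ode} becomes
\begin{equation}\label{nf}
\dot z=\mathcal R(z)+\mathcal Q(t,b),
\end{equation}
where
\[
\mathcal Q=\mathcal Db+\mathcal R(b)-\mathcal R(b+\mathcal B)+D_b\mathcal B\,\bigl[\mathcal Db+\mathcal R(b)+\mathcal N(t,b)\bigr].
\]
Recall that $k^{-2}=A^{-80}$. On the ball $\|b\|\le A^4$, the maps $\mathcal B$ and $\mathcal Q$ therefore have size and Lipschitz constant $O(A^{-60})$.

Let $b$ solve \eqref{ode} with data $\alpha(0)$. Let $\tilde b$ solve it with data $\alpha(0)+h$, where $h$ is supported on the mode $n=0$ and $h_0(y)=K^{-1}\chi(Ry/K)$. Through \eqref{ansatz}, these data correspond to $f$ and $f+g$. Since $R\le K$, we have $\|h\|\lesssim K^{-1}$.

\begin{lemma}\label{lem:seed}
Both solutions exist on $[0,T]$ and have norm at most $A^4$. Moreover,
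\[
\bigl|(\tilde b-b)_{e_1+e_2}(T,0)\bigr|\ge\tfrac12A^{-40}.
\]
\end{lemma}

\begin{proof}
Let $z$ and $\tilde z$ be the transformed solutions. The function $r=z-\alpha$ takes values in $X_1$, and $\|r(0)\|\lesssim A^{-60}$. While $\|r\|\le1$ and $\|b\|\le A^4$, equation \eqref{nf} gives
\[
\dot r=D\mathcal R(\alpha)r+O\bigl(A^3\|r\|^2+A^{-60}\bigr).
\]
By Duhamel's formula and the second bound in \eqref{prop},
\[
\sup\|r\|\lesssim A^{-50}+A^{13}\sup\|r\|^2 .
\]
A continuity argument shows that $b$ exists on $[0,T]$, with $\|r\|\lesssim A^{-50}$ and $\|b\|\lesssim A^3$.

Now put $d=\tilde z-z$, so that $\|d(0)-h\|\lesssim A^{-60}K^{-1}$. Consider an interval $[0,t_1]\subset[0,T]$ on which $\|\tilde b\|\le A^4$ and
\begin{equation}\label{boot}
\|d(t)\|\le A^{10}K^{-1}e^{\sqrt3t}.
\end{equation}
There $\|d\|\le A^{-30}$ and $\|\tilde b-b-d\|\lesssim A^{-60}\|d\|$. Subtracting the two copies of \eqref{nf}, we get
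\[
\|\dot d-D\mathcal R(\alpha)d\|\lesssim\bigl(A^3(\|r\|+\|d\|)+A^{-60}\bigr)\|d\|\lesssim A^{-27}\|d\| .
\]
Duhamel's formula and the first bound in \eqref{prop} now yield
\begin{equation}\label{close}
\|d(t)-S(t,0)h\|\lesssim\bigl(A^{-51}+A^9\cdot A\cdot A^{-27}\cdot A^{10}\bigr)K^{-1}e^{\sqrt3t}\lesssim A^{-7}K^{-1}e^{\sqrt3t}.
\end{equation}
It follows that $\|d(t)\|\lesssim A^9K^{-1}e^{\sqrt3t}$ and $\|\tilde b\|\lesssim A^3$. These bounds improve our two assumptions. Hence the assumptions, and with them \eqref{close}, hold on all of $[0,T]$.

The norm of $X$ controls the supremum of each component. Evaluate \eqref{growth} at $t=T$ and $y=0$, and apply \eqref{close}. This gives
\[
\bigl|(\tilde b-b)_{e_1+e_2}(T,0)\bigr|=\bigl(\tfrac1{\sqrt3}+o(1)\bigr)A^{-40}
\]
as $A\to\infty$, uniformly in $K$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Let $U$ and $\tilde U$ correspond to $b$ and $\tilde b$ through \eqref{ansatz}. Let $P$ be the sharp Fourier projection onto the ball of radius $B/R$ centered at $k(e_1+e_2)$.

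In \eqref{ansatz}, the pair $(n,\eta)$ contributes the frequency $kn+\eta/R$. If $|\eta|\le B$, this frequency lies in the ball exactly when $n=e_1+e_2$. The pairs with $|\eta|>B$ contribute $O(A^4e^{-\sigma B})$ in $\mathcal W$. Lemmas~\ref{lem:approx} and~\ref{lem:seed} therefore imply
\[
\bigl|P(u_{f+g}-u_f)(T,0)\bigr|\ge\tfrac14A^{-40}.
\]
By Cauchy--Schwarz on the ball, the left-hand side is at most
\[
C(B/R)^2k^{-1}\|u_{f+g}(T)-u_f(T)\|_{\dot H^1}.
\]
Consequently,
\[
\|u_{f+g}(T)-u_f(T)\|_{\dot H^1}\gtrsim kR^2B^{-2}A^{-40}=A^{438}.
\]
Conservation of energy gives $\|u_g(T)\|_{\dot H^1}\lesssim1$. Since $E^{2/5}=A^{400}$, this proves \eqref{coupling}.
\end{proof}

\section{Remarks}

The exponents in \eqref{mor} are optimal for large data. Take $u_0(x)=\phi(x/R)$, where $\phi$ is a fixed nonzero bump function and $R$ is large. Then $M\sim E\sim R^4$. For a smooth cutoff $\theta$ equal to one on the support of $\phi$,
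\[
\Bigl|\frac d{dt}\int\theta(x/R)|u|^2\,dx\Bigr|\lesssim R^{-1}\sqrt{ME}\sim R^3 .
\]
So mass $\gtrsim R^4$ stays in a ball of radius $O(R)$ for a time $\gtrsim R$. By H\"older's inequality,
\[
\iint|u|^{9/2}\,dx\,dt\gtrsim R^5\sim M^{3/4}E^{1/2}.
\]
The same example gives $\|u\|_{L^6_{t,x}}^6\gtrsim E^{5/4}$. Thus any polynomial that replaces \eqref{rv} must have at least this degree.

Theorem~\ref{thm:coupling} concerns the approximation of $u_{f+g}$ by $u_f+u_g$, not the size of $u_{f+g}$. It shows that the decoupling step of the induction on energy cannot be made polynomial. It does not show that the $L^6_{t,x}$-norm is large.

Finally, \eqref{l6} is polynomial in the energy for every range of frequencies with $N^2M\le E^C$. Hence, for a family of solutions whose $L^6_{t,x}$-norms grow faster than every power of the energy, that growth must come from frequencies $N$ at which $N^2M$ also exceeds every power of the energy. We have not decided whether such a family exists.

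\end{document}
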